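\documentclass[11pt,leqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\scshape{Definition}}
\newtheorem{remark}[theorem]{\scshape{Remark}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\title{Finitely presented periodic branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct regular branch groups that are both periodic and
  finitely presented.  Thus the Burnside problem for finitely
  presented groups has a negative answer already among just infinite,
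  contracting self-similar groups.  We determine all normal subgroups
  of our groups and show that their Dehn functions are polynomially
  bounded.  The proofs use only finite groups and wreath recursions.
\end{abstract}

\maketitle

\section{Introduction}

The theory of regular branch groups grew out of the Burnside problem.
Grigorchuk~\cite{Gr80} and Gupta and Sidki~\cite{GuSi83} wrote down a
few recursively defined automorphisms of a rooted tree and showed, by
a short induction on word length, that these generate an infinite
periodic group.  The same recursions control the normal subgroups, the
finite quotients and the growth of such groups.  We recall the
relevant definitions in Section~\ref{sec:prelim} and refer
to~\cite{BaGrSu03,Ne05} for the general theory.

Normal subgroups of branch groups often need very few normal
generators.  Klopsch and Thillaisundaram~\cite{KlTh25} recently
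obtained uniform bounds for the non-torsion multi-EGS groups with the
congruence subgroup property and for the regular branch \v{S}uni\'{c}
groups.  For the subgroup of relations, the classical examples behave
in the opposite way.  The Grigorchuk group and the Gupta--Sidki
$3$-group are not finitely presented, and their recursive
presentations are due to Lysionok~\cite{Ly85} and Sidki~\cite{Si87};
see~\cite{Ba03} for many further cases.  Worse, every finitely
presented group that maps onto the Grigorchuk group contains a
non-abelian free subgroup~\cite{GrHa01}.  Whether a branch group can
be finitely presented is one of the problems listed
in~\cite{BaGrSu03}.

The Burnside problem for finitely presented groups was settled only
this year.  Two preprints of OpenAI~\cite{OA26a,OA26b} give an
infinite finitely presented periodic group, namely a Steinberg group
over a finitely presented algebra, and show that it has a residually
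finite $2$-subgroup of finite index.

\smallskip

In this paper we show that periodicity and finite presentation can be
achieved together in the original setting of regular branch groups.

\begin{theorem}\label{thm:main}
  Let $S$ be a finite non-abelian simple group with trivial Schur
  multiplier.  There are a direct power $T$ of $S$ and a group $G=G_S$
  of automorphisms of the regular rooted tree of degree
  $\lvert T\rvert$ such that the following hold:
  \begin{enumerate}
  \item[\textup{(i)}] $G$ is finitely presented;
  \item[\textup{(ii)}] $G$ is periodic, and the primes that occur as
    orders of its elements are precisely the prime divisors of
    $\lvert S\rvert$;
  \item[\textup{(iii)}] $G$ is self-similar and contracting, and its
    wreath recursion is an isomorphism $G\to G\wr T$.  In particular,
    $G$ is infinite, residually finite and regular branch.
  \end{enumerate}
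\end{theorem}

\noindent For instance, $S=\SL_2(8)$ gives a finitely presented branch
$\{2,3,7\}$-group.  The construction does not depend
on~\cite{OA26a,OA26b}, and the resulting groups are of a different
kind.  Steinberg groups $\mathrm{St}_k(\Lambda)$, for $k\ge3$ and a
finitely generated ring $\Lambda$, have Kazhdan's
property~(T)~\cite{ErJa10}.  The group $G$ does not: its orbits on the
boundary of the tree are infinite and, as for every finitely generated
contracting group, of polynomial growth~\cite[Prop.~2.13.8]{Ne05}.

\begin{remark}
  The main theorem of~\cite{Ba03} includes the assertion that a
  finitely generated, contracting, self-similar regular branch group
  is never finitely presented.  If contraction is understood in the
  usual sense, recalled in Section~\ref{sec:prelim}, then
  Theorem~\ref{thm:main} shows that this assertion fails.  For the
  classical examples one lifts the wreath recursion to a finitely
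  presented cover, where it has a non-trivial kernel, and iteration
  produces infinitely many independent relations.  In our case the
  lifted recursion is injective; see
  Proposition~\ref{pro:injective}.  No result of~\cite{Ba03} is used
  below.
\end{remark}

Next we consider the questions studied in~\cite{KlTh25}, which admit
complete answers for our groups.  For $m\in\mathbb{N}_0$ and
$T_0\trianglelefteq T$, let $G(m,T_0)$ consist of those elements of
the level stabiliser $\St_G(m)$ whose sections at level $m$ all have
their root permutation in~$T_0$.

\begin{theorem}\label{thm:normal}
  The non-trivial normal subgroups of $G=G_S$ are precisely the groups
  $G(m,T_0)$ with $T_0\ne1$.  Each of them is perfect and is the
  normal closure of one element.  In particular, $G$ is just infinite
  and has the congruence subgroup property.
\end{theorem}

We are not aware of an earlier example of a finitely presented
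periodic group that is branch, or that is known to be just infinite.
Both periodicity and finite presentation hold with polynomial bounds.

\begin{corollary}\label{cor:polynomial}
  The Dehn function of $G_S$ is bounded by a polynomial.  Moreover, an
  element of word length $l\ge1$ has order at most $Cl^{\log_2e}$,
  where $e$ is the exponent of $S$ and $C$ does not depend on the
  element.
\end{corollary}

\begin{corollary}\label{cor:many}
  There are infinitely many commensurability classes of finitely
  presented periodic branch groups, and every finite group embeds in
  such a group.
\end{corollary}

The method does not yield $p$-groups: comparing abelianisations shows
that $T$ is perfect whenever $G\cong G\wr T$ is finitely generated.
We leave open whether a branch $p$-group, or a branch pro-$p$ group,
can be finitely presented.  We also make no claim about the growth or
the amenability of~$G_S$.

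\smallskip

We outline the argument.  The group is presented by amalgamating
finitely many finite groups, and we show that this presentation
implies a copy of itself at each vertex of the first level.  The
relations of each finite group are carried to the first level by a
directed subgroup that satisfies the same relations.  The directed
subgroups need defining relations in their turn, which threatens an
infinite regress.  The regress stops because these new relations all
have the same shape, so that one directed subgroup carries all of
them, and because $c$ directed subgroups can be cut out of
$O(\sqrt c)$ auxiliary ones.  Relations are carried only up to a
central extension, and this is where the Schur multiplier enters.  For
periodicity, we take $T=K^n$ with $n$ large compared with the exponent
of~$T$, and we place the sections of the generators so far apart that
words shrink faster than powers can lengthen them.  The relations
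which make neighbouring sections commute cannot be placed so sparsely;
a weighted length function compensates for them.

Several ingredients have precedents.  Directed generators go back
to~\cite{Gr80}, and P.~M.~Neumann~\cite{Neu86} used perfect directed
subgroups to construct a finitely generated group $G\cong G\wr\mathrm{Alt}(6)$.
A finite set of rules that enforces a rescaled copy of itself is the
principle behind the tile sets of Durand, Romashchenko and
Shen~\cite{DuRoSh12}.  Shortening presentations by means of
permutation actions is a theme of~\cite{GuKaKaLu08}.
Petschick~\cite{Pe23} used rooted groups of small exponent and large
diameter to bound element orders.

\smallskip

\noindent\textit{Organisation.}  Section~\ref{sec:prelim} fixes
terminology and records two facts about finite groups.  The group
$G_S$ is defined in Section~\ref{sec:groups}.  In
Section~\ref{sec:presentation} we introduce a finitely presented cover
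and prove that its wreath recursion is injective.
Section~\ref{sec:contraction} completes the proof of
Theorem~\ref{thm:main}, and Section~\ref{sec:normal} contains the
remaining proofs.

\medskip

\noindent\textit{Notation.}  Groups act on the right, and we write
$g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.  The trivial group counts as a
direct power of~$S$, and $\mathbb{N}_0=\{0,1,2,\dots\}$.


\section{Preliminaries}\label{sec:prelim}

\subsection{Rooted trees and wreath recursions}
Let $T$ be a non-trivial finite group.  We write $X$ for the set $T$,
on which $T$ acts by right multiplication, and we regard the set $X^*$
of words over $X$ as a rooted tree.  For a group $\Gamma$ put
$\Gamma\wr T=\Gamma^X\rtimes T$.  An element $g=(g_x)_{x\in X}\,t$ has
\emph{sections} $g_x$ and \emph{root permutation}~$t$, and
\[
  (gg')_x=g_x\,g'_{xt}\qquad\text{for $g'\in\Gamma\wr T$.}
\]
Let $\delta_x(\gamma)\in\Gamma^X$ be the element with section $\gamma$
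at $x$ and trivial sections elsewhere.  Then
$\delta_x(\gamma)^t=\delta_{xt}(\gamma)$ for $t\in T$.

A \emph{wreath recursion} is a homomorphism
$\psi\colon\Gamma\to\Gamma\wr T$.  By the sections and the root
permutation of $g\in\Gamma$ we mean those of $\psi(g)$; sections at
deeper vertices are obtained by iteration.  The rule
$(xu)^g=(xt)\,u^{g_x}$, for $x\in X$ and $u\in X^*$, defines an action
of $\Gamma$ on~$X^*$.  An element acts trivially if and only if its
root permutation is trivial and all of its sections act trivially.
Hence $\psi$ induces an embedding of the image $G\le\Aut X^*$ of
$\Gamma$ into $G\wr T$, which we treat as an inclusion.  The groups
$G$ obtained in this way are \emph{self-similar}.  Induction on the
level shows that an element $g\in G$ with $g=\delta_x(g)$ is trivial.

\subsection{Branch groups and contraction}
Let $G$ be self-similar.  The \emph{level stabiliser} $\St_G(m)$ is
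the kernel of the action on~$X^m$.  The group $G$ is \emph{regular
  branch} if it is transitive on every level and has a subgroup $G_0$
of finite index with $G_0^X\le G_0$.  It has the \emph{congruence
  subgroup property} if each subgroup of finite index contains a level
stabiliser.  It is \emph{contracting} if there is a finite subset of
$G$ which, for each $g\in G$, contains the sections of $g$ at all
sufficiently deep vertices.  An infinite group is \emph{just infinite}
if its proper quotients are finite.

If $G=G\wr T$, then iteration gives $G=G^{X^m}\rtimes T_m$, where
$T_m$ is the $m$-fold iterated wreath product of~$T$.  In this case
$\St_G(m)=G^{X^m}$, and $G$ is regular branch with $G_0=G$.

\subsection{Finite groups with composition factors $S$}
From now on $S$ is a finite non-abelian simple group with
$H_2(S,\mathbb{Z})=0$.  Examples are $\SL_2(8)$ and $\SL_k(2)$ for
$k\ge5$; see~\cite{Ka87}.

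\begin{lemma}\label{lem:finite}
  The following hold:
  \begin{enumerate}
  \item[\textup{(i)}] quotients and finite subdirect products of
    finite direct powers of $S$ are direct powers of~$S$;
  \item[\textup{(ii)}] if $U$ is a perfect group and $Q=U/R$ is a
    finite quotient all of whose composition factors are isomorphic
    to~$S$, then $R=[R,U]$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (i) is standard.  For (ii) we use integral homology;
  see~\cite[Ch.~VII]{Br82}.  By the Lyndon--Hochschild--Serre spectral
  sequence, the condition $H_1=H_2=0$ is preserved under extensions.
  Hence $H_2(Q)=0$, and the claim follows from the exact sequence
  $H_2(Q)\to R/[R,U]\to H_1(U)$.
\end{proof}


\section{The groups $G_S$}\label{sec:groups}

Let $e$ be the exponent of~$S$, and put
\[
  L=2e(4e+1)\qquad\text{and}\qquad n=2L+1.
\]
The generators of $G_S$ will be indexed by a finite set $V$ of
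\emph{symbols}, and its relations by a finite set $\Sigma$ of
\emph{cells}.  These two sets depend only on~$n$.  We define them
first, then the group $T$, and finally the recursion.

\subsection{Symbols and cells}
We start with the set of \emph{basic} symbols
\[
  B=\{k_1,\dots,k_n,d_0,d_0'\},\qquad\text{and put}\qquad
  J=\{0,1,2,3,4\}\sqcup B.
\]
We add two symbols $d_j,d_j'$ for each $j\in J\smallsetminus\{0\}$,
and two symbols $p_{a,s},q_{a,s}$ for each $1\le a\le4$ and
$1\le s\le2n$.  A cell is a quadruple
$\sigma=(\sigma_1,\sigma_2,\sigma_3,\sigma_4)$ of symbols; a shorter
tuple is to be completed by repeating its last entry.  The
\emph{primary cells} are
\begin{enumerate}
\item[(C1)] $(k_i,k_{i'})$, for $1\le i<i'\le n$;
\item[(C2)] $(d_j,d_j',k_i)$, for $j\in J$ and $1\le i\le n$;
\item[(C3)] $(d_0,d_0',d_j,d_j')$, for $j\in J\smallsetminus\{0\}$;
\item[(C4)] $(d_a,d_a',p_{a,s})$ and $(d_a,d_a',q_{a,s})$, for
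  $1\le a\le4$ and $1\le s\le2n$.
\end{enumerate}
The set $\mathcal{T}$ of \emph{types} consists of the primary cells
and one further element~$\star$.  As
\[
  \lvert\mathcal{T}\rvert=\tbinom n2+n(n+7)+(n+6)+16n+1\le4n^2,
\]
we may fix an injection $\tau\mapsto(\rho(\tau),\gamma(\tau))$ from
$\mathcal{T}$ into $\{1,\dots,2n\}^2$.  We complete $V$ by adding
symbols $b_{\tau,a}$, for $\tau\in\mathcal{T}$ and $1\le a\le4$.  We
complete $\Sigma$ by adding
\begin{enumerate}
\item[(C5)] the \emph{selection cells}
  $(p_{a,\rho(\tau)},q_{a,\gamma(\tau)},b_{\tau,a})$, for
  $\tau\in\mathcal{T}$ and $1\le a\le4$;
\item[(C6)] the \emph{directed cells}
  $\beta_\tau=(b_{\tau,1},b_{\tau,2},b_{\tau,3},b_{\tau,4})$, for
  $\tau\in\mathcal{T}$.
\end{enumerate}
Every cell is given a type: a primary cell is its own type, all
selection cells have type~$\star$, and $\beta_\tau$ has type~$\tau$.
Let $\Sigma_\tau$ be the set of cells of type~$\tau$.  Thus
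$\Sigma_\tau=\{\tau,\beta_\tau\}$ for a primary cell~$\tau$, while
$\Sigma_\star$ consists of $\beta_\star$ and the selection cells.

\subsection{Wires and diagrams}
Let $C\le S$ be a subgroup of odd prime order.  Put $K=S^\mu$, with
$\mu$ so large that a basis of the elementary abelian group
$C^\mu\le K$ contains the following pairwise distinct elements:
\begin{itemize}
\item a \emph{hub} $\eta_v$ for each $v\in V$;
\item a \emph{site} $\kappa_\sigma$ for each $\sigma\in\Sigma$;
\item $n+2$ \emph{probes} of $w$, for each $w\in B$;
\item an element $z_c$ for each
  $c=(\sigma,\sigma',v,v')\in\Sigma^2\times V^2$ with
  $\sigma\ne\sigma'$.
\end{itemize}
We call $\kappa_\sigma z_c$ and $\kappa_{\sigma'}z_c$ the
\emph{witnesses} of~$c$.  The hubs, sites, probes and witnesses are
the \emph{nodes}.  They are pairwise distinct, and $1$ is not a node.
Let $Y\subseteq K$ be the set of nodes that are not probes.

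Now set $T=K^n=K_1\times\dots\times K_n$ and $X=T$.  The group $T$ has
exponent~$e$.  For $u\in K$ write $\bar u=(u,\dots,u)\in X$, and put
$x_\sigma=\bar\kappa_\sigma$.  Two points of $X$ are \emph{adjacent}
if they differ in exactly one coordinate.  For a node $u$ that is not
a hub and for $v\in V$, the \emph{wire from $u$ to $v$} is the path
\[
  (u,u,\dots,u),\quad(\eta_v,u,\dots,u),\quad\dots,\quad
  (\eta_v,\dots,\eta_v,u),\quad(\eta_v,\dots,\eta_v,\eta_v).
\]
Its \emph{ends} are the nodes $u$ and $\eta_v$, and its \emph{label}
is~$v$.  Every coordinate of every point of a wire is one of its ends.

\begin{definition}\label{def:diagrams}
  For $j\in J$ we define a subset $E_j\subseteq X$ and a labelling
  $\ell_j\colon E_j\to V$.
  \begin{enumerate}
  \item[(i)] The set $E_0$ is the union of the wires from the probes
    of $w$ to $w$, for $w\in B$, and of the wires from
    $\kappa_\sigma z_c$ to $v$ and from $\kappa_{\sigma'}z_c$ to $v'$,
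    for all $c=(\sigma,\sigma',v,v')$ as above.
  \item[(ii)] For $1\le a\le4$, the set $E_a$ is the union of the
    wires from $\kappa_\sigma$ to $\sigma_a$, for $\sigma\in\Sigma$.
  \item[(iii)] For $w\in B$, the set $E_w$ is obtained from
    $(K\smallsetminus Y)^n$ by removing the points $\bar\pi$, where
    $\pi$ runs through the probes of the basic symbols other than~$w$.
  \end{enumerate}
  In (i) and (ii) a point receives the label of a wire on which it
  lies.  In (iii) all points receive the label~$w$.  From now on,
  `wire' means one of the wires in (i) or~(ii).
\end{definition}

Observe that $\bar\eta_v\in E_0$ for every $v\in V$, and that
$\ell_a(x_\sigma)=\sigma_a$.

\begin{lemma}\label{lem:diagrams}
  For every $j\in J$ the following hold:
  \begin{enumerate}
  \item[\textup{(i)}] $\ell_j$ is well defined, and adjacent points of
    $E_j$ have the same label;
  \item[\textup{(ii)}] $\ell_j$ and $\ell_0$ agree on $E_j\cap E_0$;
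  \item[\textup{(iii)}] each $y\in E_j$ is joined to $\bar\eta_v$,
    where $v=\ell_j(y)$, by a path in $E_j$ followed by a path
    in~$E_0$.
  \end{enumerate}
  Furthermore,
  \begin{enumerate}
  \item[\textup{(iv)}] for all $v,w\in B$ and
    $t\in T\smallsetminus\{1\}$ there is $y\in E_0$ with
    $\ell_0(y)=v$ and $ty\in E_w$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Suppose first that $0\le j\le4$.  A node that is not a hub is an end
  of at most one of the wires making up $E_0$ and~$E_j$.  Hence any
  two of these wires with a common end have the same label.  Equal or
  adjacent points share a coordinate, so (i) and (ii) follow.  For
  (iii), follow a wire through~$y$.

  Now let $j=w\in B$.  Then (i) is trivial.  A point of $E_0$ without
  coordinates in $Y$ is of the form $\bar\pi$ for a probe~$\pi$, and
  this gives~(ii).  From any point of $E_w$ we can reach $\bar1$
  inside $E_w$ by changing the coordinates to $1$, one at a time.
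  Thus $E_w$ is connected.  It contains $\bar\pi$ for a probe $\pi$
  of~$w$, and following the wire from $\pi$ we obtain~(iii).

  For (iv), write $t=(t_1,\dots,t_n)$ and let $\pi$ be a probe of~$v$.
  If $t\bar\pi\notin E_w$, then either $t_i\in Y\pi^{-1}$ for some
  $i$, or $t_1=\pi'\pi^{-1}$ for a probe $\pi'\ne\pi$.  The probes do
  not occur when elements of $Y$ are written in the chosen basis.
  Hence, for each~$i$, the first condition holds for at most
  one~$\pi$.  As $\lvert C\rvert$ is odd, the second condition also
  holds for at most one~$\pi$.  So one of the $n+2$ probes of $v$
  satisfies $t\bar\pi\in E_w$, and we take $y=\bar\pi$.
\end{proof}

\subsection{The recursion}
Let $H=\prod_{t\in T}S_t$ be a direct product of copies of~$S$.  For
$y\in T$ let $\theta_y$ be the automorphism of $H$ that shifts each
$S_t$ to~$S_{ty}$.  Since $\lvert T\rvert\ge\mu$, we can fix
epimorphisms $\varphi_i\colon H\to K_i$ for $1\le i\le n$.  Let $F$ be
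the free product of copies $H_v$ of $H$, for $v\in V$.  We write
$v(h)$ for the copy of $h\in H$ in $H_v$, and call it a \emph{letter}.

\begin{definition}\label{def:G}
  The wreath recursion $\psi\colon F\to F\wr T$ is given by
  \begin{align*}
    \psi(k_i(h))&=\varphi_i(h)\in T,
    &\psi(b_{\tau,a}(h))&=\prod_{\sigma\in\Sigma_\tau}
                          \delta_{x_\sigma}(\sigma_a(h)),\\
    \psi(d_j(h))&=\prod_{y\in E_j}\delta_y\bigl(\ell_j(y)(h)\bigr),
    &\psi(p_{a,s}(h))&=\prod_{\rho(\tau)=s}\psi(b_{\tau,a}(h)),\\
    \psi(d_j'(h))&=\prod_{y\in E_j}
                   \delta_y\bigl(\ell_j(y)(\theta_y(h))\bigr),
    &\psi(q_{a,s}(h))&=\prod_{\gamma(\tau)=s}\psi(b_{\tau,a}(h)).
  \end{align*}
  The group $G=G_S$ is the image of $F$ in $\Aut X^*$.
\end{definition}

In each product the factors have disjoint supports, so each formula
defines a homomorphism on~$H$.  Let $G_v$ be the image of $H_v$
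in~$G$; it is a direct power of~$S$.  For a cell $\sigma$, let
$F_\sigma=\langle H_{\sigma_1},\dots,H_{\sigma_4}\rangle$ and let
$G_\sigma$ be its image in~$G$.  Put $U=H*H*H*H$.  Sending the $a$th
free factor to $H_{\sigma_a}$ defines an epimorphism
$U\to F_\sigma$, which we write as $\omega\mapsto\omega(\sigma)$.
Directly from the definition,
\begin{equation}\label{equ:directed}
  \psi(\omega(\beta_\tau))=\prod\nolimits_{\sigma\in\Sigma_\tau}
  \delta_{x_\sigma}(\omega(\sigma))\qquad\text{for $\omega\in U$.}
\end{equation}
For $\tau\in\mathcal{T}$ we set
\[
  R_\tau=\{\omega\in U\mid\text{$\omega(\sigma)$ is trivial in $G$ for
    all $\sigma\in\Sigma_\tau\smallsetminus\{\beta_\tau\}$}\}
  \trianglelefteq U.
\]

\begin{proposition}\label{pro:cells}
  The following hold:
  \begin{enumerate}
  \item[\textup{(i)}]
    $\langle G_{d_j},G_{d_j'}\rangle=\prod_{y\in E_j}\delta_y(G_{\ell_j(y)})$
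    for every $j\in J$;
  \item[\textup{(ii)}] if $\sigma$ is not a directed cell, then each
    section of an element of $F_\sigma$ lies in one of the free
    factors~$H_v$;
  \item[\textup{(iii)}] $R_\tau$ is the kernel of $U\to G_{\beta_\tau}$
    for every $\tau\in\mathcal{T}$;
  \item[\textup{(iv)}] every $G_\sigma$ is finite, and all its
    composition factors are isomorphic to~$S$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) One inclusion is clear.  Let $y\in E_j$, $t\in T$,
  $h\in S_{ty}$ and $h'\in S_t$.  For $y'\ne y$ the elements $h$ and
  $\theta_{y'}(h')$ lie in different direct factors of~$H$.  Therefore
  \[
    \psi\bigl([d_j(h),d_j'(h')]\bigr)
    =\delta_y\bigl(\ell_j(y)([h,\theta_y(h')])\bigr).
  \]
  The commutators $[h,\theta_y(h')]$ generate $S_{ty}$, and varying
  $t$ gives the other inclusion.

  \smallskip

  We prove (ii) and (iv) together for the cells that are not directed.
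  In case (C1) all sections are trivial and $G_\sigma\cong K\times K$.
  In case (C2), the section at $x$ of an element of $F_\sigma$ is a
  product of sections of letters at points of the coset $xK_i$.  By
  Lemma~\ref{lem:diagrams}(i), the points of $E_j$ in this coset all
  have the same label.  This gives~(ii).  By (i), the group $G_\sigma$
  is the extension by $K_i$ of a direct product of groups~$G_v$, with
  one factor for each point of~$E_jK_i$.  In case (C3) we use
  Lemma~\ref{lem:diagrams}(ii), and $G_\sigma$ is a direct product of
  groups $G_v$ indexed by $E_0\cup E_j$.  In cases (C4) and (C5), all
  letters have trivial root permutation, and their sections lie in
  $H_{\ell_a(y)}$ at $y\in E_a$ and are trivial elsewhere.  Here
  $G_\sigma$ is a subdirect product of groups~$G_v$, and
  Lemma~\ref{lem:finite}(i) applies.

  \smallskip

  (iii) By~\eqref{equ:directed}, the kernel is contained in~$R_\tau$.
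  Conversely, for $\omega\in R_\tau$, the image $g\in G$ of
  $\omega(\beta_\tau)$ satisfies $g=\delta_{x_{\beta_\tau}}(g)$ and is
  therefore trivial.

  Finally, (iii) shows that $G_{\beta_\tau}\cong G_\tau$ for a primary
  cell~$\tau$, and that $G_{\beta_\star}$ is a subdirect product of
  the groups $G_\sigma$ for the selection cells~$\sigma$.  The latter
  are direct powers of~$S$.  This proves (iv) for the directed cells.
\end{proof}

Since $U$ is finitely generated and perfect,
Proposition~\ref{pro:cells} and Lemma~\ref{lem:finite}(ii) show that
\begin{equation}\label{equ:R-tau}
  R_\tau\text{ is finitely generated}\qquad\text{and}\qquad
  R_\tau=[R_\tau,U].
\end{equation}


\section{A presentation that reproduces itself}\label{sec:presentation}

\begin{definition}
  Let $R$ be the normal closure in $F$ of the elements
  $\omega(\sigma)$, where $\tau\in\mathcal{T}$, $\sigma\in\Sigma_\tau$
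  and $\omega\in R_\tau$.  Put $P=F/R$.
\end{definition}

The group $P$ is finitely presented by~\eqref{equ:R-tau}, and it maps
onto $G$ by Proposition~\ref{pro:cells}(iii).  We write $P_v$ and
$P_\sigma$ for the images of $H_v$ and $F_\sigma$ in~$P$, and we keep
the notation $v(h)$ for the images of letters.

Call a subgroup of $P$ \emph{faithful} if it maps injectively to~$G$.
An identity between elements of one faithful subgroup holds in $P$ as
soon as it holds in~$G$.  The definition of $R_\tau$ and
Proposition~\ref{pro:cells}(iii) show that $P_\sigma$ is faithful
whenever $\sigma$ is primary or directed.  Every symbol occurs in such
a cell, so every $P_v$ is faithful.  By (C2), so are the subgroups
\[
  M_j=\langle P_{d_j},P_{d_j'}\rangle,\qquad j\in J.
\]
By (C1), the subgroups $P_{k_i}\cong K_i$ commute pairwise.  They thus
generate a copy of $T$ in~$P$, which we identify with~$T$.

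\begin{lemma}\label{lem:induced}
  The recursion $\psi$ induces a wreath recursion
  $\psi_P\colon P\to P\wr T$.
\end{lemma}

\begin{proof}
  It suffices to show that $\psi(\omega(\sigma))\in R^X$ for
  $\sigma\in\Sigma_\tau$ and $\omega\in R_\tau$.  For
  $\sigma=\beta_\tau$ this follows from~\eqref{equ:directed}.  Let
  $\sigma\ne\beta_\tau$.  As $\omega(\sigma)$ is trivial in~$G$, its
  root permutation is trivial and its sections are trivial in~$G$.  By
  Proposition~\ref{pro:cells}(ii), each section lies in some~$H_v$.
  Since $P_v$ is faithful, the section lies in~$R$.
\end{proof}

The rest of this section is devoted to the following result.

\begin{proposition}\label{pro:injective}
  The recursion $\psi_P$ is injective.
\end{proposition}

We shall construct a left inverse.  For $j\in J$, $y\in E_j$ and
$h\in H$, Proposition~\ref{pro:cells}(i) provides a unique element
$m_{j,y}(h)\in M_j$ whose image in $G$ is $\delta_y(\ell_j(y)(h))$.
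The map $m_{j,y}\colon H\to P$ is a homomorphism.  We define
homomorphisms $\lambda\colon F\to P$ and $\lambda_x\colon F\to P$, for
$x\in X=T$, by
\[
  \lambda(v(h))=m_{0,\bar\eta_v}(h)^{\bar\eta_v^{\,-1}}
  \qquad\text{and}\qquad\lambda_x(f)=\lambda(f)^x.
\]

\begin{lemma}\label{lem:local}
  We have $m_{j,y}(h)=\lambda_y(\ell_j(y)(h))$ for all $j\in J$,
  $y\in E_j$ and $h\in H$.
\end{lemma}

\begin{proof}
  Suppose that $y,y'\in E_j$ differ only in the $i$th coordinate, so
  that $t=y^{-1}y'\in K_i$.  The elements $m_{j,y}(h)^t$ and
  $m_{j,y'}(h)$ lie in the faithful subgroup belonging to the cell
  $(d_j,d_j',k_i)$.  By Lemma~\ref{lem:diagrams}(i) they have the same
  image in~$G$, so they are equal.  Hence $m_{j,y}(h)^{y^{-1}}$ is
  constant along paths in~$E_j$.  In the same way, (C3) and
  Lemma~\ref{lem:diagrams}(ii) give $m_{j,y}(h)=m_{0,y}(h)$ for
  $y\in E_j\cap E_0$.  Now apply Lemma~\ref{lem:diagrams}(iii).
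\end{proof}

\begin{lemma}\label{lem:arrays}
  Let $v\in V\smallsetminus\{k_1,\dots,k_n\}$ and $h\in H$.  Then
  \begin{equation}\label{equ:array}
    v(h)=\prod\nolimits_{x\in X}\lambda_x(v(h)_x)\qquad\text{in $P$,}
  \end{equation}
  where the factors commute pairwise.  Consequently, $P$ is generated
  by the subgroups $P_w$ with $w\in B$.
\end{lemma}

\begin{proof}
  We first show that $P_v\le M_j$, where $j$ is the first index
  of~$v$ if $v$ is one of $d_j,d_j',p_{j,s},q_{j,s}$, and where $j=a$
  if $v=b_{\tau,a}$.  For $d_j$ and $d_j'$ there is nothing to prove.
  By Proposition~\ref{pro:cells}(i), the groups $G_{p_{a,s}}$ and
  $G_{q_{a,s}}$ lie in the image of~$M_a$.  As the cells (C4) give
  faithful subgroups, $P_{p_{a,s}}$ and $P_{q_{a,s}}$ lie in~$M_a$.

  Since $\tau\mapsto(\rho(\tau),\gamma(\tau))$ is injective, the
  identity
  \begin{equation}\label{equ:selection}
    [p_{a,\rho(\tau)}(h),q_{a,\gamma(\tau)}(h')]=b_{\tau,a}([h,h'])
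  \end{equation}
  holds in $G$ for all $\tau$, $a$ and $h,h'\in H$.  For fixed $h$ and
  $h'$ it is expressed by one and the same element of $U$ for all
  selection cells.  This element belongs to~$R_\star$, and so
  \eqref{equ:selection} holds in~$P$.  As $H$ is perfect, we obtain
  $P_{b_{\tau,a}}\le M_a$.

  With this choice of $j$, every non-trivial section $v(h)_x$ has
  $x\in E_j$ and lies in $H_{\ell_j(x)}$.  By Lemma~\ref{lem:local},
  the corresponding factor $\lambda_x(v(h)_x)$ lies in $M_j$ and has
  image $\delta_x(v(h)_x)$ in~$G$.  The first assertion follows
  because $M_j$ is faithful.  For the second, note that each factor
  in~\eqref{equ:array} is a $T$-conjugate of an element of~$M_0$.
\end{proof}

The next lemma is the central step: the defining relations of $P$
imply a copy of themselves at the first level.

\begin{lemma}\label{lem:reproduce}
  We have $\lambda(R)=1$.
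\end{lemma}

\begin{proof}
  Let $c=(\sigma,\sigma',v,v')$ with $\sigma\ne\sigma'$.  The distinct
  points $x_\sigma\bar z_c$ and $x_{\sigma'}\bar z_c$ of $E_0$ have
  labels $v$ and~$v'$.  As $M_0$ is faithful, Lemma~\ref{lem:local}
  shows that $\lambda_{x_\sigma\bar z_c}(H_v)$ and
  $\lambda_{x_{\sigma'}\bar z_c}(H_{v'})$ commute.  Conjugating by
  $\bar z_c^{\,-1}$ and letting $v,v'$ vary, we obtain
  \begin{equation}\label{equ:sites-commute}
    [\lambda_{x_\sigma}(F),\lambda_{x_{\sigma'}}(F)]=1
    \qquad\text{for distinct cells $\sigma,\sigma'$.}
  \end{equation}
  It follows that, for every type $\tau$,
  \begin{equation}\label{equ:directed-P}
    \omega(\beta_\tau)=\prod\nolimits_{\sigma\in\Sigma_\tau}
    \lambda_{x_\sigma}(\omega(\sigma))\qquad
    \text{in $P$, for all $\omega\in U$.}
  \end{equation}
  Indeed, both sides are homomorphisms in~$\omega$, and they agree on
  the four free factors of $U$ by Lemma~\ref{lem:arrays}.

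  Let $\sigma\in\Sigma_\tau$ and $\omega\in R_\tau$.  Then the left
  side of~\eqref{equ:directed-P} is trivial.  Hence
  $\lambda_{x_\sigma}(\omega(\sigma))$ lies in the group generated by
  the $\lambda_{x_{\sigma'}}(F)$ with $\sigma'\ne\sigma$.
  By~\eqref{equ:sites-commute}, it centralises
  $\lambda_{x_\sigma}(F)$.  Thus the homomorphism $U\to P$,
  $\omega\mapsto\lambda(\omega(\sigma))$, is trivial on $[R_\tau,U]$,
  and this group equals $R_\tau$ by~\eqref{equ:R-tau}.  So $\lambda$
  kills all the normal generators of~$R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:injective}]
  By Lemma~\ref{lem:reproduce}, we may regard each $\lambda_x$ as an
  endomorphism of~$P$.  Let $v,w\in B$ and
  $t\in T\smallsetminus\{1\}$, and choose $y$ as in
  Lemma~\ref{lem:diagrams}(iv).  The groups $m_{0,y}(H)$ and
  $m_{w,ty}(H)$ lie in the faithful subgroup belonging to the cell
  $(d_0,d_0',d_w,d_w')$.  Their images in $G$ commute, since
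  $y\ne ty$.  By Lemma~\ref{lem:local}, this means that
  $\lambda_y(P_v)$ commutes with $\lambda_{ty}(P_w)$.  Conjugating by
  $y^{-1}$, we see that $\lambda_1(P_v)$ commutes with
  $\lambda_t(P_w)$.

  The subgroups $P_w$ with $w\in B$ generate $P$, by
  Lemma~\ref{lem:arrays}.  Hence $[\lambda_1(P),\lambda_t(P)]=1$, and
  conjugation by $T$ shows that the groups $\lambda_x(P)$, $x\in X$,
  commute pairwise.  Together with $\lambda_x(g)^t=\lambda_{xt}(g)$,
  this shows that
  \[
    \Phi\colon P\wr T\to P,\qquad
    (g_x)_{x\in X}\,t\mapsto
    \Bigl(\prod\nolimits_{x\in X}\lambda_x(g_x)\Bigr)\,t
  \]
  is a homomorphism.  The composite $\Phi\circ\psi_P$ fixes the
  letters $k_i(h)$ by definition, and all other letters by
  Lemma~\ref{lem:arrays}.  It is therefore the identity.
\end{proof}


\section{Contraction and periodicity}\label{sec:contraction}

In this section we show that $P=G$ and that $G$ is periodic.  Both
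facts come from one estimate in the free product~$F$.

A \emph{syllable} is an element of $F_\sigma$ for a specified
cell~$\sigma$.  It is \emph{heavy} if $\sigma$ is of the form (C2) or
(C3) with $j\in B$, and \emph{light} otherwise.  Every letter is a
syllable, and the letters of basic symbols can be regarded as light
syllables.  By Proposition~\ref{pro:cells}(ii)
and~\eqref{equ:directed}, sections of syllables are syllables.  We
give light syllables weight $1$ and heavy syllables weight $4e+1$.
For $f\in F$, let $\lVert f\rVert$ be the least total weight of an
expression of $f$ as a non-empty product of syllables.

\begin{lemma}\label{lem:block}
  Let $f\in F$ be a product of at most $L$ syllables, of which $\nu$
  are heavy.  Then each section $f_x$ is a single syllable or a
  product of at most $2\nu+1$ light syllables.
\end{lemma}

\begin{proof}
  A cell contains at most two of the symbols $k_1,\dots,k_n$.  As
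  $2L<n$, we can write $f$ as a product of letters in which some $k_i$
  does not occur.  None of these letters changes the $i$th coordinate
  of a point of~$X$.  Let $u\in K$ be the $i$th coordinate of~$x$.
  Then $f_x$ is a product of sections of these letters at points $y$
  whose $i$th coordinate is~$u$.

  Consider a letter with a non-trivial section at such a point~$y$.
  By Definition~\ref{def:G} there are two possibilities:
  \begin{enumerate}
  \item[(a)] its symbol is $d_w$ or $d_w'$ with $w\in B$, the point
    $y$ lies in~$E_w$, and the section lies in~$H_w$;
  \item[(b)] the section lies in~$H_v$, where $v$ is the label of a
    wire through~$y$; such a wire has $u$ as an end.
  \end{enumerate}

  \smallskip

  \noindent\textsl{Case 1:} $u\in Y$.  Then (a) does not occur.  If
  $u$ is the site of a cell~$\sigma$, the wires with end $u$ have
  labels $\sigma_1,\dots,\sigma_4$, and so $f_x\in F_\sigma$.  If $u$
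  is a hub or a witness, all wires with end $u$ have the same
  label~$v$, and so $f_x\in H_v$.

  \smallskip

  \noindent\textsl{Case 2:} $u\notin Y$.  If $u$ is a probe, then
  exactly one wire has $u$ as an end, and its label $v$ is basic.
  Otherwise (b) does not occur, and we let $v$ be any basic symbol.
  Possibility (a) arises only within heavy syllables, so each light
  syllable of $f$ contributes an element of $H_v$ to~$f_x$.  A heavy
  syllable from a cell $(d_w,d_w',k_{i'})$ contributes an element
  of~$H_w$.  One from a cell $(d_0,d_0',d_w,d_w')$ contributes an
  element of $H_w$ or of~$H_v$, by Lemma~\ref{lem:diagrams}(ii).
  Merging the contributions of consecutive light syllables, we write
  $f_x$ as a product of at most $2\nu+1$ letters of basic symbols.
\end{proof}

A \emph{successor} of $f\in F$ is a first-level section of $f$ or
of~$f^e$.  Note that successors of syllables are syllables.

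\begin{proposition}\label{pro:descent}
  Every successor $f'$ of $f\in F$ satisfies
  \begin{equation}\label{equ:halving}
    \lVert f'\rVert\le\tfrac12\lVert f\rVert+4e+1.
  \end{equation}
  If $f=f_0,f_1,f_2,\dots$ is a sequence in which each term is a
  successor of the preceding one, then $f_r$ is a syllable for all
  $r\ge\lfloor\log_2\lVert f\rVert\rfloor+3$.
\end{proposition}

\begin{proof}
  Write $f$ as a product of $l$ syllables, of which $\nu$ are heavy,
  with $\lVert f\rVert=l+4e\nu$.  Both $f$ and $f^e$ are products of
  at most $el$ syllables, of which at most $e\nu$ are heavy.  Cut such
  a product into at most $el/L+1$ blocks of at most $L$ syllables.  By
  Lemma~\ref{lem:block}, the sections of a block with $\nu'$ heavy
  syllables have weight at most $4e+1+2\nu'$.  Since $L=2e(4e+1)$,
  \[
    \lVert f'\rVert\le(4e+1)\Bigl(\frac{el}{L}+1\Bigr)+2e\nu
    =\frac{l+4e\nu}{2}+4e+1.
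  \]

  Iterating~\eqref{equ:halving} gives
  $\lVert f_r\rVert\le2^{-r}\lVert f\rVert+8e+2$.  Weights are
  integers, so $\lVert f_r\rVert\le8e+2$ for
  $r=\lfloor\log_2\lVert f\rVert\rfloor+1$.  Thus $f_r$ is a product
  of at most $8e+2$ syllables, of which at most $2$ are heavy.  As
  $e(8e+2)=L$, Lemma~\ref{lem:block} applies directly to $f_r$
  and~$f_r^{\,e}$.  It shows that $f_{r+1}$ is a syllable or a product
  of at most $4e+1$ light syllables.  In the first case $f_{r+2}$ is a
  syllable.  In the second case we apply Lemma~\ref{lem:block} once
  more, with $\nu=0$, and reach the same conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  (i) We show that $P\to G$ is injective.  Let $f\in F$ be trivial
  in~$G$.  At every vertex, the section of $f$ is trivial in $G$ and
  has trivial root permutation.  By Proposition~\ref{pro:descent},
  there is a level at which all sections of $f$ are syllables.  At the
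  next level, by Proposition~\ref{pro:cells}(ii)
  and~\eqref{equ:directed}, each section lies in some $H_v$ or in some
  $F_\sigma$.  If $\sigma$ is primary or directed, or if the section
  lies in~$H_v$, then the section belongs to $R$ by faithfulness.  If
  $\sigma$ is a selection cell, then the sections one level further
  down lie in groups $H_v$ and hence in~$R$.

  By Proposition~\ref{pro:injective}, an element of $F$ lies in $R$
  if its root permutation is trivial and all its first-level sections
  lie in~$R$.  Working upwards level by level, we conclude that
  $f\in R$.  Hence $G=P$ is finitely presented.

  \smallskip

  (ii) Let $e_0$ be the least common multiple of the exponents of the
  finite groups~$G_\sigma$.  By Proposition~\ref{pro:cells}(iv), its
  prime divisors divide~$\lvert S\rvert$.  For every $f\in F$, the
  power $f^e$ has trivial root permutation, because $T$ has
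  exponent~$e$.  So, in~$G$, the order of $f$ divides $e$ times the
  least common multiple of the orders of the sections of~$f^e$.
  Proposition~\ref{pro:descent} and induction show that the order of
  $f$ in $G$ divides
  \begin{equation}\label{equ:order}
    e_0\,e^{\lfloor\log_2\lVert f\rVert\rfloor+3}.
  \end{equation}
  Conversely, $G$ contains $T$ and hence a copy of~$S$.

  \smallskip

  (iii) By Proposition~\ref{pro:descent}, all sufficiently deep
  sections of an element of $G$ lie in the finite set
  $\bigcup_\sigma G_\sigma$.  Thus $G$ is contracting.  Moreover, $G$
  contains~$T$, and by Proposition~\ref{pro:cells}(i) it contains
  $\delta_{\bar\eta_v}(G_v)$ for every $v\in V$.  These subgroups
  generate $G\wr T$, so $G=G\wr T$.  The remaining assertions follow
  as explained in Section~\ref{sec:prelim}.
\end{proof}


\section{Normal subgroups and the Dehn function}\label{sec:normal}

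In this section we prove Theorem~\ref{thm:normal} and
Corollaries~\ref{cor:polynomial} and~\ref{cor:many}.  We use that $G$
is perfect, being generated by the perfect groups~$G_v$.  For
$u\in X^m$ we write $\delta_u$ for the embedding of $G$ as the factor
at $u$ in $\St_G(m)=G^{X^m}$.

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
  For $T_0\trianglelefteq T$, the group $G(0,T_0)=G^X\rtimes T_0$ is
  perfect and normal in~$G$.  Hence so is
  $G(m,T_0)=G(0,T_0)^{X^m}$.

  Let $1\ne N\trianglelefteq G$, and let $m$ be maximal with
  $N\le\St_G(m)$.  Since $G=G^{X^m}\rtimes T_m$ with $T_m$ transitive
  on~$X^m$, the projections of $N$ to the factors of $G^{X^m}$ are all
  equal to one normal subgroup $N_0$ of~$G$.  By the choice of~$m$,
  some $g\in N_0$ has root permutation $t\ne1$.  For $x\in X$ and
  $g_1,g_2\in G$ we have $xt\ne x$, and therefore
  \[
    \bigl[[\delta_x(g_1),g],\delta_x(g_2)\bigr]
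    =\delta_x([g_1^{-1},g_2]).
  \]
  As $G$ is perfect, $N_0$ contains~$G^X$.  So $N_0=G(0,T_0)$ with
  $1\ne T_0\trianglelefteq T$.  For each $u\in X^m$, the group $N$
  contains $[N,\delta_u(N_0)]=\delta_u([N_0,N_0])=\delta_u(N_0)$.
  Thus $N=G(m,T_0)$.

  The group $T_0$ is a product of simple direct factors of~$T$.  Let
  $t_0\in T_0$ have a non-trivial component in each of them.  By what
  we have shown, $G(m,T_0)$ is the normal closure of $\delta_u(t_0)$.
  Finally, $G(m,T_0)$ contains $\St_G(m+1)$, which gives the last
  assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polynomial}]
  The bound on orders follows from~\eqref{equ:order}, since an element
  of word length $l$ has a preimage $f\in F$ with
  $\lVert f\rVert=O(l)$.

  For the Dehn function, fix a finite presentation of $G$ on the
  disjoint union of the sets~$G_\sigma$, and give these generators the
  weights of the corresponding syllables.  Let $D(W)$ be the largest
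  area of a word of weight at most $W$ that represents~$1$.  Also fix
  words for the elements of $T$ and for the elements $\delta_x(g)$,
  where $x\in X$ and $g$ is a generator.  Substitution extends
  $\delta_x$ to words.

  Take a word of weight at most $W$ that represents~$1$, and cut it
  into blocks of at most $L$ generators as in the proof of
  Proposition~\ref{pro:descent}.  Each block can be rewritten as
  $\prod_x\delta_x(\mathbf{u}_x)\,t$, where $t\in T$ and the words
  $\mathbf{u}_x$ are those given by Lemma~\ref{lem:block}.  There are
  only finitely many possible blocks, so this costs $O(W)$ in total.
  Next we move the elements of $T$ to the right, where they cancel,
  and sort the other factors according to~$x$.  This takes $O(W^2)$
  applications of finitely many identities.  We arrive at
  $\prod_x\delta_x(\mathbf{w}_x)$, where each $\mathbf{w}_x$
  represents $1$ and has weight at most $W/2+4e+1$.  Since $\delta_x$
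  is a homomorphism, it multiplies areas by at most a constant.
  Hence, for some constant~$C$,
  \[
    D(W)\le CW^2+C\,D(W/2+4e+1),
  \]
  and $D$ is bounded by a polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
  By Theorem~\ref{thm:normal}, each subgroup of finite index in $G_S$
  contains a level stabiliser, and hence a copy of~$G_S$.  By
  Theorem~\ref{thm:main}(ii), the commensurability class of $G_S$
  therefore determines the set of prime divisors of~$\lvert S\rvert$.
  The groups $S=\SL_k(2)$, $k\ge5$, give infinitely many such sets,
  and every finite group embeds in one of them.
\end{proof}


\end{document}
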